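\documentclass[12pt]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Amin}{A_{\min}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{thm}{\sc Theorem}[section]
\newtheorem*{thmA}{\sc Theorem A}
\newtheorem*{thmB}{\sc Theorem B}
\newtheorem*{cor*}{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{rem}[thm]{\sc Remark}

\title{Symplectic squeezing of convex domains and\\ Clarke's duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a bounded convex domain in $\R^{2n}$ embeds symplectically into the cylinder of area $a$ if and only if its boundary carries a closed characteristic of action at most $a$. A smooth strongly convex domain even embeds, together with its boundary, into a closed ellipsoid with the same minimal action. It follows that the cylindrical capacity and the displacement energy of a convex domain equal the minimal action in every dimension. This strengthens the theorem of Abbondandolo--Kang and Irie on the capacity from symplectic homology. The two equalities were previously known in dimension at most four.
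\end{abstract}

\section*{Introduction}

Let $C$ be a convex domain, that is, a non-empty open convex subset of $\R^{2n}$. We use the coordinates $z_j=(q_j,p_j)$ and the symplectic form
\[
\omega := \sum_{j=1}^n dp_j\wedge dq_j,
\]
and we ask for which numbers $a>0$ the domain $C$ embeds symplectically into the cylinder
\[
Z(a) := \{ z\in \R^{2n} \mid \pi |z_1|^2<a\}.
\]
If $C$ is bounded, then $\partial C$ carries closed characteristics, in a generalized sense when it is not smooth. Their minimal action is denoted by $\Amin(C)$, and a closed characteristic with this action is called a systole. If $C$ is unbounded, $\Amin(C)$ denotes the supremum of $\Amin$ over the bounded convex domains contained in $C$.

A normalized capacity is a function $c$ on the subsets of $\R^{2n}$ which is monotone, invariant under the symplectomorphisms of $\R^{2n}$, homogeneous of degree two under dilations, and equal to $a$ both on $Z(a)$ and on the ball $\{\pi|z|^2<a\}$. The smallest one is the Gromov width. The largest one is the cylindrical capacity $c_Z$, the infimum of the numbers $a$ such that a symplectomorphism of $\R^{2n}$ maps the given set into $Z(a)$.

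The Ekeland--Hofer and the Hofer--Zehnder capacity of a convex domain are equal to $\Amin$, see \cite{eh89,hz90}. In \cite{ak22}, Abbondandolo and Kang identified the filtered Floer complex of a convex Hamiltonian with the Morse complex of Clarke's dual functional. They deduced that the capacity from symplectic homology satisfies
\begin{equation}
\label{AK}
c_{SH}(C)=\Amin(C)
\end{equation}
for every bounded convex domain with smooth boundary. Irie \cite{iri22} gave an independent proof. The isomorphism has since been extended to integer coefficients \cite{aek24} and to the $S^1$-equivariant theory \cite{mat24,deu26}. As $c_{SH}(C)$ is the action of a closed characteristic, the content of \eqref{AK} is the upper bound $c_{SH}(C)\le \Amin(C)$. Our main result shows that this bound comes from a symplectic embedding.

\begin{thmA}
Let $n\ge 1$. A convex domain $C\subset \R^{2n}$ admits a symplectic embedding into $Z(a)$ if and only if $\Amin(C)\le a$.
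\end{thmA}

The domain need not be smooth, symmetric or bounded, and the value $a=\Amin(C)$ is allowed. The necessity of the condition is due to Hofer and Zehnder \cite{hz90}, so what is new is the embedding. The theorem is proven in Section \ref{sec:A}, together with the next statement, in which $e$ is Hofer's displacement energy.

\begin{cor*}
Every bounded convex domain $C\subset \R^{2n}$ satisfies
\[
c_Z(C)=e(C)=\Amin(C).
\]
In particular, $c(C)\le \Amin(C)$ for every normalized capacity $c$.
\end{cor*}

Thus \eqref{AK} holds for every normalized capacity whose value on $C$ is the action of a closed characteristic, regardless of how it is constructed. We do not use or extend the chain isomorphism of \cite{ak22}. It is the conclusion drawn from it that we strengthen.

For $n=2$, the corollary is a theorem of Abbondandolo, Edtmair and Kang \cite{aek24}. They combine the isomorphism of \cite{ak22} with holomorphic curves to show that a systole bounds a disk-like global surface of section, and then apply \cite{edt24}. This argument is specific to dimension four. For $n\ge 3$, as far as we know, the equality $c_Z=\Amin$ was available only for special classes of convex domains, such as those that are invariant under the diagonal circle action (see \cite{ghr22}, and \cite{ch23} for monotone toric domains). For centrally symmetric domains, Gluskin and Ostrover \cite{go16} proved that $c_Z\le 4\Amin$.

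In \cite{ak22}, the identity \eqref{AK} was offered as evidence for the conjecture that all normalized capacities agree on convex domains. Haim-Kislev and Ostrover \cite{ho24} then found convex domains whose Gromov width is smaller than $\Amin$. So of the two inequalities $c\ge \Amin$ and $c\le \Amin$ that make up the conjecture, the first one is false, and by the corollary the second one is true in every dimension.

Our second result controls the embedding up to the boundary. A smooth strongly convex domain is a bounded convex domain whose boundary is smooth and has a positive definite second fundamental form.

\begin{thmB}
Let $C\subset\R^{2n}$ be a smooth strongly convex domain, let $\gamma$ be any systole of $\partial C$, and set $a:=\Amin(C)$. Then there are a number $b>a$ and a symplectomorphism $\phi$ of $\R^{2n}$ such that
\[
\phi(\overline{C})\subset \Bigl\{ z\in\R^{2n} \;\Big|\; \frac{\pi|z_1|^2}{a}+\sum_{j=2}^n \frac{\pi |z_j|^2}{b}\le 1\Bigr\}
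\]
and $\phi$ maps $\gamma$ onto the circle $\{\pi|z_1|^2=a,\ z_2=\dots=z_n=0\}$.
\end{thmB}

In particular, $\phi(\overline{C})$ lies in the closure of $Z(a)$ and meets its boundary exactly along $\phi(\gamma)$. For $n=2$ this is \cite[Corollary 1]{aek24}, and the version with an ellipsoid is \cite[Lemma 6]{can26}. Theorem B is proven in Sections \ref{sec:ruling} and \ref{sec:B}.

Here is the idea of the construction, which involves no holomorphic curves. Let $\gamma$ be a systole, parametrized on $[0,1]$ and translated so that $\gamma(0)=0$. The hyperplanes
\[
\{x\in \R^{2n}\mid \omega(x,\gamma(t))=0\},\qquad 0<t<1,
\]
sweep over $C$. The characteristics of such a hyperplane are the lines parallel to $\gamma(t)$, and its velocity at the point $x$ is measured by $\omega(x,\dot\gamma(t))$. Along a characteristic, this velocity is an affine function with slope $\omega(\gamma(t),\dot\gamma(t))$, and by convexity it is bounded from above on $C$ by the same number. Hence each characteristic sweeps forward through $C$ a symplectic area of at most $\frac12\omega(\gamma,\dot\gamma)\,dt$. These areas add up to $\Amin(C)$.

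If the hyperplanes foliated $C$, this would give the embedding. In general they cross each other inside $C$, so we replace them by the boundaries of the convex regions that have not yet been swept. Only one face of such a boundary moves. The danger is that a characteristic could pass through this face several times. Clarke's duality rules this out: exchanging two arcs of a systole shows that
\[
\omega(\gamma(s),\gamma(t))\ge 0 \qquad \text{for } 0\le s\le t\le 1,
\]
and this inequality says that a characteristic which has reached the moving face never leaves it.

Several tools are borrowed. Haim-Kislev \cite{hai19} reordered the velocities of loops in Clarke's principle in order to compute $\Amin$ for polytopes. Hyperplane cuts and their relation with chords of systoles appear in work on subadditivity \cite{akp14,hai19,hai25}. We also use the total positivity of the Gaussian kernel \cite{kar68}, and a standard way of passing from a family of embeddings of compact sets to an embedding of their union, see \cite{pv15}.

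\paragraph{Outlook} Minimality of the action enters the construction only through the above inequality. Convexity is also needed for the bound on the velocity, and our method says nothing about dynamically convex domains. Nor does it give lower bounds for the Gromov width.

\numberwithin{equation}{section}

\tableofcontents

\section{Clarke's duality and the positivity of systoles}
\label{sec:clarke}

Hamiltonian vector fields are defined by $dH=\omega(\cdot,X_H)$. So the linear function $\omega(\cdot,v)$ has the constant Hamiltonian vector field $v$. Set $\T:=\R/\Z$. For a convex domain $C$ and a Lipschitz loop $z:\T\to\R^{2n}$ we define
\[
A(z):=\frac12\int_\T\omega(z,\dot z)\,dt,\qquad h_C(v):=\sup_{x\in C}\omega(x,v),\qquad \ell_C(z):=\int_\T h_C(\dot z)\,dt .
\]
Neither $A$ nor $\ell_C$ changes when $z$ is translated or monotonically reparametrized. A \emph{closed characteristic} on $\partial C$ is a Lipschitz loop $\gamma$ in $\partial C$, which we parametrize with constant non-zero speed, such that for almost every $t$
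\begin{equation}
\label{support}
\omega(x,\dot\gamma(t))\le \omega(\gamma(t),\dot\gamma(t))\qquad \forall x\in \overline C .
\end{equation}
This is the usual notion when $\partial C$ is smooth. A closed characteristic satisfies $\ell_C(\gamma)=2A(\gamma)$. We use Clarke's dual action principle in the following form, see \cite{cla79,cla81}, \cite[Section 1.5]{hz94} and, for non-smooth domains, \cite{ao14}.

\begin{thm}
\label{clarke}
If $C$ is a bounded convex domain, then $\partial C$ has a systole, $\Amin(C)>0$, and every Lipschitz loop $z$ satisfies
\begin{equation}
\label{isop}
4\,\Amin(C)\,A(z)\le \ell_C(z)^2 .
\end{equation}
\end{thm}

The principle is often stated for $0\in C$ and with $\int_\T h_C(\dot z)^2\,dt$ on the right-hand side. One obtains \eqref{isop} by parametrizing $z$ so that $h_C(\dot z)$ is constant. Systoles give equality in \eqref{isop}, and hence $\Amin$ is monotone under inclusions.

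We call a loop $\gamma:\T\to\R^{2n}$ \emph{positive} if
\begin{equation}
\label{positive}
\omega\bigl(\gamma(s)-\gamma(r),\gamma(t)-\gamma(r)\bigr)\ge 0\qquad\text{whenever } r<s<t<r+1 .
\end{equation}

\begin{lem}
\label{lem:positive}
Every systole of a bounded convex domain $C$ is positive. If $C$ is smooth and strongly convex, then the inequality \eqref{positive} is strict.
\end{lem}

\begin{proof}
Cut the systole $\gamma$ at $r$, $s$ and $t$ into three arcs, and denote the left-hand side of \eqref{positive} by $T$. Then $A(\gamma)$ is the sum of $T/2$ and of the actions of the three loops obtained by closing up each arc by its chord. Let $z$ be the loop made of translates of the same arcs, with the first two in the opposite order. The three actions stay the same, while $T/2$ changes its sign. So
\[
A(z)=A(\gamma)-T,\qquad \ell_C(z)=\ell_C(\gamma)=2A(\gamma),
\]
and \eqref{isop} gives $T\ge 0$.

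Assume that $C$ is smooth and strongly convex and that $T=0$. Then $z$ gives equality in \eqref{isop}, and it has a corner at which its velocity jumps from $\dot\gamma(t)$ to $\dot\gamma(r)$. A systole of a smooth domain is a simple curve, so $\gamma(t)\ne\gamma(r)$. These points are the unique maximizers on $\overline C$ of $\omega(\cdot,\dot\gamma(t))$ and $\omega(\cdot,\dot\gamma(r))$. Therefore
\[
h_C(\dot\gamma(t)+\dot\gamma(r))<h_C(\dot\gamma(t))+h_C(\dot\gamma(r)).
\]
Replace the part of $z$ within time $\epsilon$ from the corner by a segment. For $\epsilon$ small, this lowers $\ell_C$ by at least a fixed positive multiple of $\epsilon$ and changes $A$ by $O(\epsilon^2)$. This contradicts \eqref{isop}.
\end{proof}

The next lemma is needed only for unbounded domains.

\begin{lem}
\label{lem:unbounded}
Let $C$ be a convex domain with $a:=\Amin(C)<+\infty$. Then $C$ is contained in a convex domain whose boundary carries a positive closed characteristic of action $a$.
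\end{lem}

\begin{proof}
If $C$ contains a ray with direction $u$, then $C+\R u$ is the increasing union of the translates $C-ku$, $k\ge 1$. So it has the same $\Amin$ as $C$. After finitely many such enlargements and a translation, we may assume that $0\in C$ and $C=C+V$, where $V$ is a linear subspace such that $C\cap V^\perp$ is bounded.

Let $\gamma_j$ be a systole of $C_j:=C\cap\{|x|<j\}$. Then $A(\gamma_j)$ increases to $a$. The domains $C_j$ contain a fixed ball and $\ell_{C_j}(\gamma_j)\le 2a$, so the speeds of the loops $\gamma_j$ are bounded. After translating them by suitable vectors in $V$ and passing to a subsequence, these loops converge uniformly, and their derivatives weakly in $L^2$. The limit is a positive Lipschitz loop $\gamma$ in $\overline C$ with $A(\gamma)=a$. For each $i$, the convexity of $h_{C_i}$ gives
\[
\ell_{C_i}(\gamma)\le\liminf_{j\to\infty}\ell_{C_i}(\gamma_j)\le 2a .
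\]
By monotone convergence, $\ell_C(\gamma)\le 2A(\gamma)$. Parametrize $\gamma$ with constant speed. Since $\omega(\gamma,\dot\gamma)\le h_C(\dot\gamma)$, these two functions must agree almost everywhere. This is \eqref{support}, and it forces $\gamma$ to lie in $\partial C$.
\end{proof}

\section{Symplectic coordinates from a moving hyperplane}
\label{sec:sweep}

By a \emph{sweep} we mean a smooth family of affine functions
\[
F_t(x)=\omega(x,v_t)+b_t,\qquad t\in\R,
\]
together with numbers $t_*<t_0<t_1<t^*$, such that for some $c_0>0$
\begin{equation}
\label{sweep}
\omega(v_s,v_t)\ge c_0\,(t-s)\qquad\text{whenever } t_*\le s\le t\le t^* .
\end{equation}
The \emph{flux} of a segment from $x$ to $x+lv_t$, $l\ge 0$, in the hyperplane $\{F_t=0\}$ is the number
\[
\int_0^l (\partial_tF_t)(x+\varrho\, v_t)\,d\varrho .
\]

In this section we fix a sweep and an open ball $B\subset\R^{2n}$. The construction depends on a small parameter $\mu>0$. The letter $M$ stands for constants that do not depend on $\mu$ and may change from line to line.

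Set $y:=\omega(v_{t_*},\cdot)$, choose $y_0<\inf_B y$, and let $\Pi:=\{y=y_0\}$. The characteristics of the hyperplane $\Pi$ are the lines parallel to $v_{t_*}$. We fix an affine map $\varpi:\Pi\to\R^{2n-2}$ which has these lines as fibers and pulls the standard symplectic form $\omega'$ of $\R^{2n-2}$ back to $\omega|_\Pi$.

Call a curve \emph{admissible} if its velocity lies in the convex hull of the vectors $v_s$ with $t_0-2\mu\le s\le t_1+\mu$. Such a curve has bounded speed. By \eqref{sweep}, if $\mu$ is small then $y$ grows along it at a rate of at least $c_0(t_0-t_*)/2$. Hence there is an open ball $B'\supset B$, independent of $\mu$, which contains all admissible curves from $\Pi$ to $B$. Moreover, admissible curves in $B'$ have duration at most $M$.

We now define a smooth substitute for the maximum of $F_s$ over $t_0\le s\le t$. Fix a smooth convex function $m:\R\to\R$ with $m(r)=\max\{r,0\}$ for $|r|\ge 1$. For $t$ in $I:=(t_0-\mu,t_1+\mu)$ we set
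\[
\begin{split}
R_t(x)&:=\mu^4\log\int_{t_0-2\mu}^{t-\mu^2}\exp\Bigl(\frac{F_s(x)+\mu(t-s)}{\mu^4}\Bigr)\,ds,\\
S_t(x)&:=R_t(x)+\mu^4\, m\Bigl(\frac{F_t(x)-R_t(x)}{\mu^4}\Bigr).
\end{split}
\]
As functions of $(t,x)$, they satisfy
\begin{equation}
\label{dS}
dS=\theta\,dF+(1-\theta)\,dR,\qquad\text{where } \theta:=m'\bigl(\mu^{-4}(F-R)\bigr)\in[0,1].
\end{equation}
The pair $(t,x)$ is called \emph{flat} if $F_t(x)-R_t(x)>\mu^4$. Near a flat pair we have $S=F$.

\begin{lem}
\label{lem:estimates}
If $\mu$ is small enough, then the following facts hold at every $(t,x)\in I\times B'$.
\begin{enumerate}[(a)]
\item $F_t\le S_t\le \max_{t_0-2\mu\le s\le t}F_s+M\mu$.
\item If $F_t-F_s\ge 2\mu(t-s)$ for all $s\in[t_0-2\mu,t]$, then $(t,x)$ is flat.
\item If $F_t-R_t\ge-\mu^4$, then $\partial_tF_t>0$.
\item $\partial_tR_t\ge\mu$. If $F_t-R_t\le\mu^4$, then also $\partial_tR_t\le 4\mu$.
\item $\partial_tS_t>0$.
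\end{enumerate}
\end{lem}

\begin{proof}
Fix $(t,x)$ and set $L(s):=F_s(x)+\mu(t-s)$. Then $L(t)=F_t(x)$ and $|L'|,|L''|\le M$. We have
\[
R_t\le\max_{[t_0-2\mu,\,t-\mu^2]}L+M\mu^4,\qquad \max\{F_t,R_t\}\le S_t\le\max\{F_t,R_t\}+\mu^4 .
\]
This proves (a). Under the assumption of (b), the maximum of $L$ above is at most $F_t-\mu^3$, and (b) follows.

Restricting the integral in the definition of $R_t$ to $[t-\mu^2-\mu^4,t-\mu^2]$, we find
\[
R_t\ge L(t-\mu^2)-M\mu^4|\log\mu| .
\]
So, under the assumption of (c), the mean value of $L'$ on $[t-\mu^2,t]$ is at least $-M\mu^2|\log\mu|$. Therefore
\[
\partial_tF_t=L'(t)+\mu\ge\mu-M\mu^2|\log\mu|>0 .
\]

For (d), we differentiate:
\[
\partial_tR_t=\mu+\mu^4\exp\Bigl(\frac{L(t-\mu^2)-R_t}{\mu^4}\Bigr).
\]
This gives the lower bound, and also the upper one if $L(t-\mu^2)\le R_t$. In the remaining case we have $L(t-\mu^2)>R_t\ge L(t)-\mu^4$. Then the mean value of $L'$ on $[t-\mu^2,t]$ is less than $\mu^2$, and hence $L'\le M\mu^2\le\mu$ on $[t-2\mu^2,t]$. It follows that $L\ge L(t-\mu^2)-\mu^4$ on the interval $[t-\mu^2-\mu^3,t-\mu^2]$. Restricting the integral to this interval, we get
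\[
\exp(\mu^{-4}R_t)\ge \tfrac13\,\mu^3\exp\bigl(\mu^{-4}L(t-\mu^2)\bigr),
\]
and so $\partial_tR_t\le 4\mu$. Finally, (e) follows from \eqref{dS}, (c) and (d).
\end{proof}

\begin{prop}
\label{prop:coord}
If $\mu$ is small enough, then there are an open set $W\subset B'$ and a symplectic embedding
\[
\Theta=(\tau,\sigma,w):W\to I\times\R\times\R^{2n-2}\subset\R^{2n}
\]
with the following properties.
\begin{enumerate}[(i)]
\item For $x\in W$, the number $\tau(x)$ is the unique zero of $t\mapsto S_t(x)$ in $I$. Every $x\in B$ with $S_{t_0}(x)\le 0\le S_{t_1}(x)$ belongs to $W$ and satisfies $\sigma(x)>0$.
\item Each non-empty fiber of $(\tau,w)$ is a connected curve, which we call a leaf. If $t$ is the value of $\tau$ on it, then its velocity lies in the convex hull of the vectors $v_s$ with $t_0-2\mu\le s\le t$. The function $\sigma$ increases strictly along the leaf and vanishes at one of its points.
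\item Call a point $x$ of this leaf flat if $(t,x)$ is flat. The flat points form a possibly empty open final arc of the leaf. This arc is a straight segment in $\{F_t=0\}$ with velocity $v_t$. On it we have $\partial_tF_t>0$, and the increment of $\sigma$ along any of its subsegments is the flux.
\item The oscillation of $\sigma$ on the rest of the leaf is at most $M\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $U$ be the set of points $x\in B'$ such that $S_t(x)=0$ for some $t\in I$. By Lemma \ref{lem:estimates} (e), $U$ is open, and this zero $t=\tau(x)$ is unique and depends smoothly on $x$. On $U$ we define
\[
Y(x):=X_{S_t}(x),\qquad N(x):=\partial_tS_t(x)>0,\qquad\text{where } t=\tau(x).
\]
Differentiating the identity $S_{\tau(x)}(x)=0$, we obtain
\begin{equation}
\label{iY}
\omega(Y,\cdot)=N\,d\tau .
\end{equation}
In particular, $\tau$ is constant along the orbits of $Y$. The vector $X_{R_t}(x)$ is an average of the vectors $v_s$ with $t_0-2\mu\le s\le t-\mu^2$, and
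\begin{equation}
\label{XS}
X_{S_t}=\theta\,v_t+(1-\theta)X_{R_t}.
\end{equation}
So $X_{S_t}$ is complete and its orbits are admissible. Each of them crosses $\Pi$ exactly once, and does so transversally.

Let $W$ be the union of the orbits of $Y$ in $U$ that meet $\Pi$. This is an open set. If $x\in U\cap B$ and $t=\tau(x)$, then the orbit of $X_{S_t}$ from $\Pi$ to $x$ stays in $B'\cap\{S_t=0\}\subset U$. Hence $U\cap B\subset W$. For $x\in W$, let $\rho(x)$ be the point where the orbit of $x$ meets $\Pi$. We set $w(x):=\varpi(\rho(x))$, and we let $\sigma(x)$ be the time in which the flow of $Y/N$ takes $\rho(x)$ to $x$. These maps are smooth, and (i) holds.

Since $dS_t(v_{t_*})=y(X_{S_t})>0$, the function $S_t$ has at most one zero on each fiber of $\varpi$. So $(\tau(x),w(x))$ determines $\rho(x)$. It follows that the fibers of $(\tau,w)$ are the orbits of $Y$ in $W$, that $\Theta$ is injective, and that (ii) holds. Consider the closed two-form
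\[
\omega-d\sigma\wedge d\tau-w^*\omega'
\]
on $W$. By \eqref{iY} it has $Y$ in its kernel, so it is invariant under the flow of $Y$. It also restricts to zero on the transversal $\Pi\cap W$. Therefore it vanishes, and $\Theta$ is symplectic.

Along a leaf on which $\tau=t$, formulas \eqref{XS} and \eqref{sweep} give
\begin{equation}
\label{noreturn}
d(F_t-R_t)(Y)=\omega(Y,v_t-X_{R_t})=\omega(X_{R_t},v_t)\ge c_0\,\mu^2 .
\end{equation}
So the flat points form an open final arc. There $F_t=S_t=0$, $Y=v_t$ and $d\sigma(Y)=N=\partial_tF_t$. This proves (iii).

On the part of the leaf where $F_t-R_t\le-\mu^4$ we have $N=\partial_tR_t\le 4\mu$, and this part has duration at most $M$. On the part where $|F_t-R_t|\le\mu^4$ we have $N\le M$ by \eqref{dS} and Lemma \ref{lem:estimates} (d). By \eqref{noreturn}, this part has duration at most $2\mu^2/c_0$. Since $d\sigma(Y)=N$, statement (iv) follows.
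\end{proof}

\begin{rem}
\label{rem:param}
Suppose that $F$, $B$, $y_0$ and $\varpi$ depend smoothly on a parameter $\delta$, and that $c_0$ can be chosen locally uniformly in $\delta$. Then the constants $M$ and the threshold for $\mu$ are locally uniform in $\delta$. For $x\in W\cap B$, the point $\Theta(x)$ does not depend on the choice of $B'$. It is obtained by solving an ordinary differential equation and applying the implicit function theorem, so it depends smoothly on $(\delta,\mu,x)$.
\end{rem}

\section{The embedding into the cylinder}
\label{sec:A}

The aim of this section is to prove the following result, and to deduce Theorem A and its corollary from it.

\begin{prop}
\label{prop:open}
Let $C$ be a convex domain whose boundary carries a positive closed characteristic $\gamma$ of action $a>0$. Then $C$ embeds symplectically into $Z(a)$.
\end{prop}

After a translation we have $\gamma(0)=\gamma(1)=0$. We extend $\gamma|_{[0,1]}$ by zero to a Lipschitz curve on $\R$, and we denote its speed on $[0,1]$ by $\nu$. For $0<\delta\le 1$ we set
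\[
k(r):=\frac{1}{\delta\sqrt{2\pi}}\exp\Bigl(-\frac{r^2}{2\delta^2}\Bigr),\qquad v_t:=\int_\R k(t-r)\gamma(r)\,dr,
\]
\[
F_t(x):=\omega(x,v_t),\qquad \beta(t):=\tfrac12\,\omega(v_t,\dot v_t).
\]

\begin{lem}
\label{lem:gauss}
\begin{enumerate}[(i)]
\item $F$ is a sweep with $(t_*,t_0,t_1,t^*)=(-1,0,1,2)$, and $c_0$ is locally uniform in $\delta$.
\item $\beta>0$ on $[0,1]$ and $\int_0^1\beta(t)\,dt\le a$.
\item Let $K\subset C$ be compact. If $\delta$ is small enough, then on $K$ we have
\[
F_0<0<F_1,\qquad \partial_tF_t<2\beta(t)\quad\forall t\in[0,1].
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) By the skew-symmetry of $\omega$,
\[
\omega(v_s,v_t)=\iint_{0<r<r'<1}\omega(\gamma(r),\gamma(r'))\,k(s-r')\,k(t-r)\Bigl(\exp\frac{(t-s)(r'-r)}{\delta^2}-1\Bigr)\,dr\,dr' .
\]
The continuous function $\omega(\gamma(r),\gamma(r'))$ is non-negative on the domain of integration because $\gamma$ is positive. It is not identically zero because $a>0$. The last factor is at least $(t-s)(r'-r)/\delta^2$. This proves \eqref{sweep}.

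(ii) The inequality \eqref{sweep} gives $2\beta\ge c_0$ on $[0,1]$. Being an average of points of $\overline C$, the point $v_t$ belongs to $\overline C$. So by \eqref{support}
\[
2\beta(t)=\int_0^1k(t-r)\,\omega(v_t,\dot\gamma(r))\,dr\le\int_0^1k(t-r)\,\omega(\gamma(r),\dot\gamma(r))\,dr .
\]
The right-hand side is non-negative, by \eqref{support} with $x=0$, and its integral over $t\in\R$ is $2a$.

(iii) Let $x\in K$ and $\kappa:=\nu\,\dist(K,\partial C)>0$. By \eqref{support},
\begin{equation}
\label{margin}
\omega(x-\gamma(r),\dot\gamma(r))\le-\kappa\qquad\text{for almost every } r\in[0,1].
\end{equation}
For $t\in[0,1]$ we have $\int_0^1k(t-r)\,dr\ge 1/3$ and $|\gamma(r)-v_t|\le\nu|r-t|+\nu\delta$. Therefore
\[
\partial_tF_t(x)-2\beta(t)=\int_0^1k(t-r)\,\omega(x-v_t,\dot\gamma(r))\,dr\le-\frac{\kappa}{3}+2\nu^2\delta,
\]
which is negative for $\delta$ small. Integrating \eqref{margin} over $[0,r]$ and over $[1-r,1]$, we get
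\[
\omega(x,\gamma(r))\le\nu^2r^2-\kappa r,\qquad \omega(x,\gamma(1-r))\ge\kappa r-\nu^2r^2\qquad\forall r\in[0,1].
\]
Multiply by $k(r)$ and integrate over $[0,1]$. The left-hand sides become $F_0(x)$ and $F_1(x)$. The integral of $rk(r)$ is asymptotic to $\delta/\sqrt{2\pi}$, while that of $r^2k(r)$ is at most $\delta^2$. So $F_0<0<F_1$ on $K$ for $\delta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:open}]
We apply Proposition \ref{prop:coord} to the above sweep and to the ball $B=\{|x|<1/\delta\}$, choosing $y_0$ and $\varpi$ smoothly in $\delta$.

Let $K\subset C$ be compact. Let $\delta(K)>0$ be such that for $\delta\le\delta(K)$ the set $K$ is contained in $B$ and satisfies the inequalities of Lemma \ref{lem:gauss} (iii). Fix such a $\delta$. If $\mu$ is small, then $S_0<0<S_1$ on $K$ by Lemma \ref{lem:estimates} (a). So $K\subset W$, and on $K$ we have $0<\tau<1$ and $\sigma>0$.

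Let $x\in K$ and $t:=\tau(x)$, and follow the leaf of $x$ from the zero of $\sigma$ to $x$. The non-flat part contributes at most $M\mu$ to $\sigma(x)$. On the flat part, the function $\partial_tF_t=\omega(\cdot,\dot v_t)$ is positive and grows at the constant rate $\omega(v_t,\dot v_t)=2\beta(t)$. Hence
\[
\sigma(x)\le M\mu+\frac{\max\{\partial_tF_t(x),0\}^2}{4\beta(t)} .
\]
By Lemma \ref{lem:gauss} (iii), the fraction is smaller than $\beta(t)$ on the compact set $[0,1]\times K$. So $\sigma<\beta(\tau)$ on $K$ if $\mu$ is small. Composing the first two components of $\Theta$ with the area-preserving embedding
\[
(t,\sigma)\mapsto\Bigl(\int_0^t\beta(s)\,ds,\ \frac{\sigma}{\beta(t)}\Bigr),
\]
and using Lemma \ref{lem:gauss} (ii), we obtain a symplectic embedding $\phi_{\delta,\mu}$ of a neighborhood of $K$ into
\[
Z':=(0,a)\times(0,1)\times\R^{2n-2}.
\]
The set $Z'$ is symplectomorphic to $Z(a)$. By Remark \ref{rem:param}, $\phi_{\delta,\mu}$ depends smoothly on $(\delta,\mu)$, and the threshold for $\mu$ is uniform for $\delta$ in a compact subset of $(0,\delta(K)]$.

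Now exhaust $C$ by compact convex sets $K_j$, each contained in the interior of the next one. Choose a decreasing sequence of positive numbers $\delta_j\le\delta(K_j)$. Then choose a decreasing sequence of positive numbers $\mu_j$ such that $\phi_{\delta,\mu}$ embeds a neighborhood of $K_j$ into $Z'$ whenever $\delta_{j+1}\le\delta\le\delta_j$ and $\mu\le\mu_j$. Set $\phi_j:=\phi_{\delta_j,\mu_j}$.

The segment from $(\delta_{j+1},\mu_{j+1})$ to $(\delta_j,\mu_j)$ gives an isotopy of symplectic embeddings of a convex neighborhood of $K_j$ into $Z'$. This neighborhood is contractible, so the isotopy is generated by a time-dependent Hamiltonian on its image. Cutting off this Hamiltonian, we find a compactly supported symplectomorphism $\psi_j$ of $Z'$ such that $\psi_j\circ\phi_{j+1}=\phi_j$ on $K_j$. Each of the embeddings
\[
\psi_1\circ\dots\circ\psi_{j-1}\circ\phi_j:K_j\to Z'
\]
extends the previous one. Together they define a symplectic embedding of $C$ into $Z'$.
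\end{proof}

\begin{proof}[Proof of Theorem A]
If $\Amin(C)\le a$, then the embedding is given by Lemmas \ref{lem:positive} and \ref{lem:unbounded} and by Proposition \ref{prop:open}.

For the converse we use the Hofer--Zehnder capacity $c_{HZ}$. It is monotone under symplectic embeddings, equals $a$ on $Z(a)$, and equals $\Amin$ on smooth strongly convex domains \cite{hz90}. Approximating $C$ from inside by such domains, we get $\Amin(C)\le c_{HZ}(C)$. So $\Amin(C)\le a$ if $C$ embeds into $Z(a)$.
\end{proof}

We shall use twice the extension after restriction principle \cite{eh89}: a symplectic embedding into $\R^{2n}$ of a neighborhood of a compact convex set agrees on this set with a compactly supported symplectomorphism of $\R^{2n}$.

\begin{proof}[Proof of the Corollary]
We may assume that $0\in C$. For $\lambda>1$, Theorem A embeds the neighborhood $\lambda C$ of $\overline C$ into $Z(\lambda^2\Amin(C))$. By the above principle, $c_Z(C)\le\Amin(C)$. A bounded subset of $Z(a)$ has displacement energy at most $a$, and $c_{HZ}\le e$ by Hofer's energy-capacity inequality, see \cite{hof93} and \cite[Section 5.5]{hz94}. Therefore
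\[
\Amin(C)\le c_{HZ}(C)\le e(C)\le c_Z(C)\le\Amin(C). \qedhere
\]
\end{proof}

\section{Sweeping a strongly convex domain along chords}
\label{sec:ruling}

From now on, $C$ is a smooth strongly convex domain, $K:=\overline C$, and $\gamma$ is a systole, of action $a$. The chords of $\gamma$ that underlie the previous section all meet at $\gamma(0)$, and this prevents control of the embedding near that point. Here we replace them by a nearby family of disjoint chords.

It is convenient to parametrize $\gamma$ on $\R/2\pi\Z$. We set
\[
f_r(x):=\omega(\gamma(r)-x,\dot\gamma(r))=\omega(\dot\gamma(r),x-\gamma(r)).
\]
By strong convexity, and since $\gamma$ is an embedding, there is $c_1>0$ such that
\begin{equation}
\label{strong}
f_r(x)\ge c_1|x-\gamma(r)|^2\quad\forall x\in K,\qquad f_r(\gamma(r'))\ge c_1\sin^2\frac{r'-r}{2}.
\end{equation}
Letting $r'$ tend to $r$, we see that $\omega(\dot\gamma,\ddot\gamma)>0$. The right-hand sides of the formulas
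\[
V(t,\cos u)=\frac{\gamma(t+u)-\gamma(t-u)}{2\sin u},\qquad P(t,\cos u)=\frac{\gamma(t+u)+\gamma(t-u)}{2}
\]
are smooth, and they are even and $2\pi$-periodic in $u$. By Whitney's theorem on even functions \cite{whi43}, the formulas hold for some smooth maps $V,P:\R/2\pi\Z\times\R\to\R^{2n}$. For $|\xi|\le 1$ we have $V(t+\pi,-\xi)=-V(t,\xi)$, and by averaging we may assume this identity for all $\xi$. Given $\lambda\ge 1$, we define
\[
v_t:=V(t,\lambda\cos t),\qquad F_t(x):=\omega\bigl(x-P(t,\lambda\cos t),v_t\bigr),
\]
so that $v_{t+\pi}=-v_t$. We also set $t_0:=\arccos(1/\lambda)$ and $t_1:=\pi-t_0$. For $t\in[t_0,t_1]$ we put
\[
u(t):=\arccos(\lambda\cos t),\qquad r_\pm(t):=t\pm u(t).
\]
Let $\Delta_t\subset\{F_t=0\}$ be the chord from $\gamma(r_-(t))$ to $\gamma(r_+(t))$. If $\lambda>1$, then $\dot u=\lambda\sin t/\sin u>1$ on $(t_0,t_1)$. So $r_-$ decreases from $t_0$ to $-t_0$, while $r_+$ increases from $t_0$ to $2\pi-t_0$. At the two ends we have
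\begin{equation}
\label{ends}
\begin{aligned}
\Delta_{t_0}&=\{\gamma(t_0)\}, & v_{t_0}&=\dot\gamma(t_0), & F_{t_0}&=-f_{t_0},\\
\Delta_{t_1}&=\{\gamma(-t_0)\}, & v_{t_1}&=-\dot\gamma(-t_0), & F_{t_1}&=f_{-t_0}.
\end{aligned}
\end{equation}

\begin{lem}
\label{lem:pencil}
If $\lambda>1$ is close enough to $1$, then:
\begin{enumerate}[(i)]
\item $F$ is a sweep, with $t_*=0$ and $t^*=(t_1+\pi)/2$;
\item $df_{r_-(t)}(v_s)>0$ for all $t\in(t_0,t_1)$ and $s\in[t_0,t]$.
\end{enumerate}
\end{lem}

\begin{proof}
The quotient $\omega(v_s,v_t)/\sin(t-s)$ extends to a smooth function of $(s,t,\lambda)$, which is symmetric in $s$ and $t$ and $\pi$-periodic in each of them. We claim that it is positive for $\lambda=1$. In this case $v_0=\dot\gamma(0)$, and for $0<t<\pi$ we have
\[
v_t=\frac{\gamma(2t)-\gamma(0)}{2\sin t},\qquad \omega(v_0,v_t)=\frac{f_0(\gamma(2t))}{2\sin t}>0,\qquad \omega(v_t,\dot v_t)=\frac{f_{2t}(\gamma(0))}{2\sin^2t}\ge\frac{c_1}{2}.
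\]
Moreover, $\omega(v_s,v_t)>0$ for $0<s<t<\pi$ by Lemma \ref{lem:positive}. This proves the claim. By compactness the quotient is positive for $\lambda$ close to $1$, and (i) follows.

For $\lambda\to 1$ we have $|r_-(t)|\le t_0\to 0$. So the function
\[
s\mapsto df_{r_-(t)}(v_s)=\omega\bigl(\dot\gamma(r_-(t)),v_s\bigr)
\]
converges in $C^1([0,\pi])$, uniformly in $t$, to the function $\omega(v_0,v_s)$ of the case $\lambda=1$. The limit is positive on $(0,\pi)$ and has simple zeros at $0$ and $\pi$. Hence, for $\lambda$ close to $1$, the subset of $[0,\pi]$ on which our function is positive is an interval. This interval contains $t$, where the value is $f_{r_-}(\gamma(r_+))/(2\sin u)$. It also contains $t_0$, because $v_{t_0}=\dot\gamma(t_0)$, the number $t_0-r_-(t)$ is small and positive, and $\omega(\dot\gamma,\ddot\gamma)>0$. This proves (ii).
\end{proof}

We fix such a $\lambda$. For $t\in[t_0,t_1]$, we now denote by $\beta(t)$ the flux of $\Delta_t$. The function $\beta$ is continuous and vanishes at $t_0$ and $t_1$.

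\begin{lem}
\label{lem:flux}
\begin{enumerate}[(i)]
\item $\beta>0$ on $(t_0,t_1)$ and $\int_{t_0}^{t_1}\beta(t)\,dt=a$.
\item Let $t\in(t_0,t_1)$. Consider a segment in $\{F_t=0\}$ with direction $v_t$, from a point $x'$ with $f_{r_-(t)}(x')\ge 0$ to a point $x\in K$. Its flux is at most $\beta(t)$, with equality only if the segment is $\Delta_t$.
\item There is a neighborhood $\mathcal N$ of $\{(t,x)\mid t\in[t_0,t_1],\ x\in\Delta_t\}$ in $\R\times\R^{2n}$ such that, for all small $\mu$, every $(t,x)\in\mathcal N$ with $t\in I$ is flat.
\end{enumerate}
\end{lem}

\begin{proof}
For $t\in(t_0,t_1)$ we introduce the positive numbers and the affine functions
\[
\beta_\pm:=|\dot r_\pm|\,f_{r_\pm}(\gamma(r_\mp)),\qquad g_\pm(x):=\frac{f_{r_\pm}(x)}{f_{r_\pm}(\gamma(r_\mp))}.
\]
Differentiating the identity
\begin{equation}
\label{chord}
2\sin u\;F_t(x)=-\omega\bigl(\gamma(r_-)-x,\gamma(r_+)-x\bigr)
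\end{equation}
with respect to $t$, we find
\begin{equation}
\label{velocity}
2\sin u\;\partial_tF_t=\beta_-(1-g_-)+\beta_+(1-g_+)\qquad\text{on }\{F_t=0\}.
\end{equation}
A translation by $\gamma(r_+)-\gamma(r_-)=2\sin u\,v_t$ raises $g_-$ by $1$ and lowers $g_+$ by $1$. So the flux of the segment in $\{F_t=0\}$ from $x'$ to $x=x'+l(\gamma(r_+)-\gamma(r_-))$, $l\ge 0$, is
\[
\frac{\beta_-+\beta_+}{2}\,(2l-l^2)-l\bigl(\beta_-\,g_-(x')+\beta_+\,g_+(x)\bigr).
\]
In particular, $\beta(t)=(\beta_-+\beta_+)/2>0$. Under the assumptions of (ii), the numbers $g_-(x')$ and $g_+(x)$ are non-negative, so the flux is at most $\beta(t)$. Equality forces $l=1$ and $g_+(x)=0$, and then $x=\gamma(r_+)$ by \eqref{strong}. This proves (ii). The function
\[
t\mapsto\frac12\int_{r_-}^{r_+}\omega(\gamma,\dot\gamma)\,dr+\frac12\,\omega\bigl(\gamma(r_+),\gamma(r_-)\bigr)
\]
has derivative $(\beta_-+\beta_+)/2$, and takes the values $0$ and $a$ at $t_0$ and $t_1$. This proves (i).

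By \eqref{velocity}, $\partial_tF_t>0$ on $\Delta_t$ for $t\in(t_0,t_1)$. This extends to $t=t_0$ and $t=t_1$ by continuity, because $\dot r_+\ge\dot u$ and \eqref{strong} give
\[
(\partial_tF_t)(\gamma(r_+))=\frac{\beta_+}{2\sin u}\ge\frac{c_1\lambda\sin t}{2}.
\]
Next, let $t_0\le s<t\le t_1$. Then $F_s<0$ at both endpoints of $\Delta_t$, and hence on $\Delta_t$. For $s=t_0$ this follows from \eqref{ends} and \eqref{strong}. For $s>t_0$ it follows from \eqref{chord} and from the strict inequality in Lemma \ref{lem:positive}, since
\[
r_-(s)<r_+(s)<r_+(t)\le r_-(t)+2\pi<r_-(s)+2\pi .
\]
So the continuous extension of $(F_t(x)-F_s(x))/(t-s)$ is positive on the compact set where $t_0\le s\le t\le t_1$ and $x\in\Delta_t$. It has a positive lower bound on a neighborhood of this set, and (iii) follows from Lemma \ref{lem:estimates} (b).
\end{proof}

\section{The embedding into the ellipsoid}
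\label{sec:B}

We apply Proposition \ref{prop:coord} to the sweep of Section \ref{sec:ruling} and to a ball $B\supset K$. Let $\mu$ be small. By \eqref{ends}, on $K$ we have $S_{t_1}\ge F_{t_1}\ge 0$. We also have $S_{t_0}\le 0$ on $K$. Indeed, $S_{t_0}=F_{t_0}$ on a fixed neighborhood of $\gamma(t_0)$ by Lemma \ref{lem:flux} (iii), and on the rest of $K$ we have $S_{t_0}\le F_{t_0}+M\mu<0$. Hence $K\subset W$ and $\tau(K)\subset[t_0,t_1]$. By Lemma \ref{lem:flux} (iii), each chord $\Delta_t$ lies in the flat part of a leaf on which $\tau=t$, and $\sigma$ increases by $\beta(t)$ along it.

\begin{lem}
\label{lem:width}
If $\mu$ is small enough, then any two points $x',x\in K$ of a leaf on which $\tau=t$ satisfy
\[
\sigma(x)-\sigma(x')\le\beta(t),
\]
with equality only if $x'=\gamma(r_-(t))$ and $x=\gamma(r_+(t))$.
\end{lem}

\begin{proof}
We may assume that $\sigma(x')\le\sigma(x)$. If $x'$ is flat, then the arc from $x'$ to $x$ is a segment in $K\cap\{F_t=0\}$, and its flux is $\sigma(x)-\sigma(x')$. For $t\in(t_0,t_1)$ the claim follows from Lemma \ref{lem:flux} (ii). For $t=t_0$ and $t=t_1$ it holds because $K\cap\{F_t=0\}=\Delta_t$ is a single point.

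It remains to prove the strict inequality when $x'$ is not flat. Suppose that for a sequence $\mu_j\to 0$ we have points $x'_j,x_j\in K$ on a leaf with $\tau=s_j$, such that $x_j'$ is not flat and $\sigma(x_j)-\sigma(x_j')\ge\beta(s_j)$. Let $x_j''$ be the last non-flat point of the arc from $x_j'$ to $x_j$. Passing to a subsequence, we may assume that $(s_j,x_j',x_j'',x_j)$ converges to some $(t,x',x'',x)$. By Lemma \ref{lem:flux} (iii),
\begin{equation}
\label{notin}
x'\notin\Delta_t\qquad\text{and}\qquad x''\notin\Delta_t .
\end{equation}
Since $S_{s_j}(x_j')=0$, Lemma \ref{lem:estimates} (a) gives in the limit
\[
F_t(x')\le 0\le\max_{t_0\le s\le t}F_s(x').
\]
If $t$ were $t_0$ or $t_1$, then \eqref{ends} and \eqref{strong} would imply $x'\in\Delta_t$. So $t\in(t_0,t_1)$ and $\beta(t)>0$.

By Lemma \ref{lem:pencil} (ii) and continuity, for large $j$ we have $df_{r_-(s_j)}(v_s)>0$ for all $s$ in $[t_0-2\mu_j,s_j]$. So $f_{r_-(s_j)}$ increases along the leaf, by Proposition \ref{prop:coord} (ii), and
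\[
f_{r_-(s_j)}(x_j'')\ge f_{r_-(s_j)}(x_j')\ge 0 .
\]
By Proposition \ref{prop:coord} (iv), we have $\sigma(x_j)-\sigma(x_j'')\ge\beta(s_j)-M\mu_j>0$ for large $j$. So the arc from $x_j''$ to $x_j$ is a segment in $\{F_{s_j}=0\}$ with direction $v_{s_j}$ and flux at least $\beta(s_j)-M\mu_j$. The limiting segment from $x''$ to $x$ satisfies the assumptions of Lemma \ref{lem:flux} (ii) and has flux at least $\beta(t)$. Hence it is $\Delta_t$, and this contradicts \eqref{notin}.
\end{proof}

We fix such a $\mu$, and we now center the intersections of $K$ with the leaves.

\begin{lem}
\label{lem:center}
There is a compactly supported smooth function $G:\R\times\R^{2n-2}\to\R$ such that $Q:=\sigma-G(\tau,w)$ satisfies $|Q|\le\beta(\tau)/2$ on $K$.
\end{lem}

\begin{proof}
The required condition is convex in $G$. Thanks to a partition of unity, it is enough to find $G$ near each point $\zeta_0=(t,w_0)$ of the compact set $(\tau,w)(K)$.

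Suppose that the leaf over $\zeta_0$ does not contain $\Delta_t$. By Lemma \ref{lem:width}, the oscillation of $\sigma$ on its intersection with $K$ is smaller than $\beta(t)$. Since $K$ is compact and $\beta$ is continuous, a suitable constant function $G$ works near $\zeta_0$.

Suppose that the leaf contains $\Delta_t$. By Lemma \ref{lem:width} it meets $K$ only in $\Delta_t$, so the leaves over points $\zeta$ close to $\zeta_0$ meet $K$ only near $\Delta_t$. If $t\in(t_0,t_1)$, then the interior of the chord lies in $C$, and the chord is transverse to $\partial C$ at both endpoints. Hence these leaves meet $K$ in arcs $\sigma_-(\zeta)\le\sigma\le\sigma_+(\zeta)$, where $\sigma_\pm$ are smooth, and we take $G:=(\sigma_-+\sigma_+)/2$.

If $t=t_0$ or $t=t_1$, then near the point $\Delta_t$ the leaf is a straight line tangent to $\partial C$. By strong convexity, a defining function of $C$ vanishes exactly to second order along it. We apply the Malgrange preparation theorem \cite[Chapter IV]{gg73} to this function in the coordinates $(\zeta,\sigma)$. It shows that near $\Delta_t$ the set $K$ has the form
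\[
\{(\sigma-G(\zeta))^2\le d(\zeta)\}
\]
for some smooth functions $G$ and $d$.

In the last two cases, $G(\zeta)$ is the midpoint of the interval of values of $\sigma$ on the intersection of $K$ with the leaf over $\zeta$, whenever this intersection is not empty. The required bound follows from Lemma \ref{lem:width}.
\end{proof}

\begin{prop}
\label{prop:closed}
There is a bi-Lipschitz symplectomorphism $\phi$ of $\R^{2n}$ which maps $K$ into the closure of $Z(a)$ and $\gamma$ onto the circle $\{\pi|z_1|^2=a,\ z_2=\dots=z_n=0\}$.
\end{prop}

\begin{proof}
Let $\chi_t$ be the Hamiltonian flow of $-G(t,\cdot)$ on $\R^{2n-2}$. The map
\[
(t,\sigma,w)\mapsto\bigl(t,\ \sigma-G(t,w),\ \chi_t^{-1}(w)\bigr)
\]
preserves $d\sigma\wedge dt+\omega'$. Its composition with $\Theta$ is a symplectic embedding of $W$ whose first two components are $\tau$ and $Q$. It maps $K$ into $D\times\R^{2n-2}$, where
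\[
D:=\{(t,s)\in\R^2\mid t_0\le t\le t_1,\ |s|\le\beta(t)/2\}.
\]
By Lemma \ref{lem:flux} (i), $D$ has area $a$. Since $Q$ increases by $\beta(t)$ along $\Delta_t$, we have
\[
(\tau,Q)\bigl(\gamma(r_\pm(t))\bigr)=\bigl(t,\pm\beta(t)/2\bigr).
\]
So the smooth loop $(\tau,Q)\circ\gamma$ parametrizes $\partial D$ bijectively. It is an immersion. Indeed, away from the parameters $\pm t_0$ the above identity shows that $d\tau(\dot\gamma)\neq 0$. At these two parameters $\dot\gamma$ is tangent to the leaf, by \eqref{ends}, and hence $dQ(\dot\gamma)\ne 0$.

Thus $D$ is a closed disk with smooth boundary. By Moser's theorem, see \cite{dm90}, some area-preserving diffeomorphism of the plane maps it onto $\{\pi|z_1|^2\le a\}$. We obtain a symplectic embedding of $W$ which maps $K$ into the closure of $Z(a)$ and $\gamma$ into $\partial Z(a)$. By the extension after restriction principle, it agrees on $K$ with a compactly supported symplectomorphism $\phi$ of $\R^{2n}$.

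The hypersurfaces $\phi(\partial C)$ and $\partial Z(a)$ are tangent along $\phi(\gamma)$. So this curve is a closed characteristic of $\partial Z(a)$, that is, a circle on which $z_2,\dots,z_n$ are constant. We conclude by composing $\phi$ with a translation.
\end{proof}

\begin{proof}[Proof of Theorem B]
Write $C=\{H<0\}$, where $H$ is smooth and has a positive definite Hessian. Let $\eta\ge 0$ be a compactly supported smooth function which equals $\dist(\cdot,\gamma)^2$ near $\gamma$ and is positive on $K\setminus\gamma$. For small $\epsilon>0$, the set
\[
C':=\{H-\epsilon\eta<0\}
\]
is a smooth strongly convex domain containing $C$. Since $\eta$ and $d\eta$ vanish along $\gamma$, this loop is a closed characteristic on $\partial C'$. By the monotonicity of $\Amin$, it is a systole of $C'$. Let $\phi$ be the symplectomorphism that Proposition \ref{prop:closed} associates with $C'$ and $\gamma$.

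For $x\in K$ we have $(H-\epsilon\eta)(x)\le-\epsilon\eta(x)$. So the closure of $C'$ contains the ball of radius $c_2\dist(x,\gamma)^2$ about $x$, where $c_2>0$ does not depend on $x$. Write $\phi(x)=(z_1,z')\in\R^2\times\R^{2n-2}$, and note that $|z'|\le\dist(\phi(x),\phi(\gamma))$. As $\phi$ is bi-Lipschitz, the closure of $Z(a)$ contains the ball of radius $c_3|z'|^2$ about $\phi(x)$, for another constant $c_3>0$. Therefore
\[
|z_1|\le\sqrt{a/\pi}-c_3|z'|^2,\qquad\text{and hence}\qquad\frac{\pi|z_1|^2}{a}+c_3\sqrt{\pi/a}\;|z'|^2\le 1 .
\]
This is the inclusion of Theorem B for every sufficiently large $b$.
\end{proof}

\begin{thebibliography}{GHR22}

\bibitem[AEK24]{aek24}
A.~Abbondandolo, O.~Edtmair, and J.~Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, {\tt arXiv:2412.01777}, 2024.

\bibitem[AK22]{ak22}
A.~Abbondandolo and J.~Kang, \emph{Symplectic homology of convex domains and Clarke's duality}, Duke Math. J. \textbf{171} (2022), 739--830.

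\bibitem[AKP14]{akp14}
A.~Akopyan, R.~Karasev, and F.~Petrov, \emph{Bang's problem and symplectic invariants}, {\tt arXiv:1404.0871}, 2014.

\bibitem[AO14]{ao14}
S.~Artstein-Avidan and Y.~Ostrover, \emph{Bounds for Minkowski billiard trajectories in convex bodies}, Int. Math. Res. Not. (2014), 165--193.

\bibitem[Can26]{can26}
D.~Cant, \emph{The strong Arnol'd chord conjecture for the boundary of a uniformly convex domain in $\R^4$}, {\tt arXiv:2606.23663}, 2026.

\bibitem[Cla79]{cla79}
F.~H. Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. \textbf{76} (1979), 186--188.

\bibitem[Cla81]{cla81}
F.~H. Clarke, \emph{Periodic solutions to Hamiltonian inclusions}, J. Differential Equations \textbf{40} (1981), 1--6.

\bibitem[CH23]{ch23}
D.~Cristofaro-Gardiner and R.~Hind, \emph{On the agreement of symplectic capacities in high dimension}, preprint, 2023.

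\bibitem[DM90]{dm90}
B.~Dacorogna and J.~Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990), 1--26.

\bibitem[Deu26]{deu26}
A.~Deutsch, \emph{Torsion phenomena in symplectic capacities via Clarke duality}, {\tt arXiv:2611.20238}, 2026.

\bibitem[Edt24]{edt24}
O.~Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. \textbf{34} (2024), 1399--1459.

\bibitem[EH89]{eh89}
I.~Ekeland and H.~Hofer, \emph{Symplectic topology and Hamiltonian dynamics}, Math. Z. \textbf{200} (1989), 355--378.

\bibitem[GO16]{go16}
E.~D. Gluskin and Y.~Ostrover, \emph{Asymptotic equivalence of symplectic capacities}, Comment. Math. Helv. \textbf{91} (2016), 131--144.

\bibitem[GG73]{gg73}
M.~Golubitsky and V.~Guillemin, \emph{Stable mappings and their singularities}, Springer, 1973.

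\bibitem[GHR22]{ghr22}
J.~Gutt, M.~Hutchings, and V.~G.~B. Ramos, \emph{Examples around the strong Viterbo conjecture}, J. Fixed Point Theory Appl. \textbf{24} (2022), {\tt arXiv:2003.10854}.

\bibitem[Hai19]{hai19}
P.~Haim-Kislev, \emph{On the symplectic size of convex polytopes}, Geom. Funct. Anal. \textbf{29} (2019), 440--463.

\bibitem[Hai25]{hai25}
P.~Haim-Kislev, \emph{Dynamical extensions of Zoll to nonsmooth convex bodies}, {\tt arXiv:2511.16644}, 2025.

\bibitem[HO24]{ho24}
P.~Haim-Kislev and Y.~Ostrover, \emph{A counterexample to Viterbo's conjecture}, {\tt arXiv:2405.16513}, 2024.

\bibitem[Hof93]{hof93}
H.~Hofer, \emph{Estimates for the energy of a symplectic map}, Comment. Math. Helv. \textbf{68} (1993), 48--72.

\bibitem[HZ90]{hz90}
H.~Hofer and E.~Zehnder, \emph{A new capacity for symplectic manifolds}, Analysis, et cetera, Academic Press, Boston, MA, 1990, pp.~405--427.

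\bibitem[HZ94]{hz94}
H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, Basel, 1994.

\bibitem[Iri22]{iri22}
K.~Irie, \emph{Symplectic homology of fiberwise convex sets and homology of loop spaces}, J. Symplectic Geom. \textbf{20} (2022), 417--470.

\bibitem[Kar68]{kar68}
S.~Karlin, \emph{Total positivity}, Stanford University Press, 1968.

\bibitem[Mat24]{mat24}
S.~Matijevi\'c, \emph{Positive ($S^1$-equivariant) symplectic homology of convex domains, higher capacities, and Clarke's duality}, {\tt arXiv:2410.13673}, 2024.

\bibitem[PV15]{pv15}
\'A.~Pelayo and S.~V\~u Ng\d{o}c, \emph{Hofer's question on intermediate symplectic capacities}, Proc. London Math. Soc. \textbf{110} (2015), 787--804.

\bibitem[Whi43]{whi43}
H.~Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

\end{thebibliography}

\end{document}
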